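\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\PN}{{\mathbb P}}
\newcommand{\KC}{{\mathbb C}}
\newcommand{\KR}{{\mathbb R}}
\newcommand{\KZ}{{\mathbb Z}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\p}{{\mathfrak p}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\begin{document}

\begin{abstract}
We prove that every deformation of a Lagrangian Grassmannian, K\"ahler or not, is a Lagrangian Grassmannian.
\end{abstract}
\title{Smooth limits of Lagrangian Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}
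\maketitle

\section*{Introduction}

A compact hermitian symmetric space $S$ is the local model of a holomorphic geometry. Manifolds carrying such a geometry have been investigated since the work of Kobayashi and Ochiai (\cite{KO}); the projective manifolds with a flat quadric structure were determined by Jahnke and Radloff (\cite{JR}). The only simply connected compact manifold with a flat $S$--structure is $S$ itself, and it is an old question whether this structure can be lost in a limit. Here we answer the question for the Lagrangian Grassmannians.

Call a compact complex manifold $X$ a {\em smooth limit} of $S$ if there is a proper holomorphic submersion onto the disc
\[\pi: \X \lra \Delta, \qquad X_0 = X, \qquad X_t \simeq S \;\mbox{ for } t \neq 0.\]
The Hirzebruch surface ${\mathbb F}_2$ is a smooth limit of $\PN_1 \times \PN_1$. For irreducible $S$, a conjecture going back to Kodaira and Spencer predicts $X \simeq S$ (\cite{KS}; see the introduction of \cite{HM}). The following is due to Siu (\cite{Si}), Hwang (\cite{Hw}) and Hwang and Mok (\cite{HM}), respectively:

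\begin{theorem}
A smooth limit $X$ of an irreducible compact hermitian symmetric space $S$ is isomorphic to $S$ provided that
\begin{enumerate}
\item $S$ is a projective space, or
\item $S$ is a hyperquadric of dimension $\ge 3$, or
\item $X$ is K\"ahler.
\end{enumerate}
\end{theorem}

The last hypothesis is a serious one, since limits of projective manifolds need not be K\"ahler (\cite{Hi}). The recent account \cite{RW} records no further space $S$ for which it has been removed. We prove:

\begin{theorem} \label{main}
Let $S = LG(n,2n)$ be the Grassmannian of Lagrangian subspaces of $\KC^{2n}$, $n \ge 2$. Then every smooth limit of $S$ is isomorphic to $S$.
\end{theorem}

\begin{corollary} \label{global}
If one fiber of a proper holomorphic submersion over a connected manifold is isomorphic to $LG(n,2n)$, then all fibers are.
\end{corollary}

This settles the conjecture for the spaces of type III, a series of unbounded rank whose first member $LG(2,4)$ is the quadric threefold.

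The difficulty is that $X$ may contain curves of degree zero or of negative degree. A line of $S$ may then break in the limit, and breaking a curve need not lower its degree. We therefore measure a rational curve by a euclidean norm of the splitting type of $T_X$ along it. The topological identity $2\,{\rm ch}_2(X) = h^2$, where $h$ generates $H^2(X,\KZ)$, gives an inequality for this norm on every surface mapping to $X$, and this inequality takes the place of an ample class. It shows that a free rational curve of least norm has the degree and the splitting type of a line. If $X \not\simeq S$, limits of vector fields move such a curve in a plane. This is impossible because $h^2$ is divisible by two.

Limits of vector fields were introduced into the problem in \cite{Si} and \cite{Hw}, and lines on the limit are the main tool of \cite{HM}. We break curves as in \cite{Mo} and \cite{MM}. Our inequality is an elementary relative of Bogomolov's (\cite{Bo}); for the role of ${\rm ch}_2$ in families of rational curves on projective manifolds see \cite{dJS}. The last step uses that $LG(n,2n)$ contains no planes, and we do not obtain the conjecture for the ordinary Grassmannians, the spinor varieties or the two exceptional spaces.

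\

\noindent {\bf Notation.} From now on $S = LG(n,2n)$, $n \ge 2$. Its dimension is $m = n(n+1)/2$, its index is $r = n+1$. We fix a family $\pi: \X \to \Delta$ as above with central fiber $X$. The field of convergent Laurent series in $t$ is denoted $K$. We shrink $\Delta$ and make base changes $t \mapsto t^k$ whenever convenient. This does not affect $X$ or the smoothness of $\pi$, and every finite extension of $K$ arises in this way.

\section{The Lagrangian Grassmannian and its limits}

\subsection{Chern classes} Let $G = Sp(2n,\KC)$, with Lie algebra $\g$. The tautological bundle $A$ on $S$ satisfies
\[0 \lra A \lra \O_S^{\oplus 2n} \lra A^* \lra 0, \qquad T_S \simeq S^2A^*,\]
and $h = c_1(A^*)$ generates $H^2(S,\KZ)$. From $c(A)c(A^*) = 1$ we get $h^2 = 2c_2(A)$, that is, $\sum x_i^2 = 0$ for the Chern roots $x_i$ of $A^*$. Since $\sum_{i \le j}(x_i+x_j)^2 = (n+2)\sum x_i^2 + h^2$, we find
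\begin{equation} \label{chern}
c_1(T_S) = rh, \qquad 2\,{\rm ch}_2(T_S) = h^2, \qquad h^2 \in 2H^4(S,\KZ).
\end{equation}
The family $\pi$ is differentiably trivial and its relative tangent bundle restricts to the tangent bundle of each fiber. Hence $H^2(X,\KZ) = \KZ h$, and (\ref{chern}) holds for $X$ as well. Degrees of curves are taken with respect to $h$.

\subsection{Ruled surfaces} Curves in $S$ other than lines lie on rational surfaces in which they move well.

\begin{lemma} \label{ruled}
Let $\gamma: \PN_1 \to S$ be a morphism over $K$ of degree $\ge 2$, birational onto its image. Then there are a $\PN_1$--bundle $Y \to \PN_1$ over $K$, a section $\Gamma$ with $\Gamma^2 \ge 2$, and a generically finite morphism $Y \to S$ which restricts to $\gamma$ on $\Gamma$.
\end{lemma}

\begin{proof}
Write $A$ for $\gamma^*A$. The bundle $A^*$ has a line subbundle of degree $\delta \ge 1$. Let $A' \subset A$ be its annihilator and let $Y$ be the bundle of lines in the symplectic rank two bundle $A'^{\perp}/A'$. A point of $Y$ is a Lagrangian subspace containing a fiber of $A'$, so we obtain $Y \to S$, mapping the fibers to lines. The subbundle $A/A'$ has degree $-\delta$ and defines a section $\Gamma$ with $\Gamma^2 = 2\delta$. As $\gamma(\PN_1)$ is not a line, the image of $Y$ is a surface.
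\end{proof}

\subsection{Trivialization} The family is bimeromorphically trivial in many ways. We select one by geometric invariant theory.

\begin{proposition} \label{triv}
After a base change there is a bimeromorphic map $f: \X \dashrightarrow S \times \Delta$ over $\Delta$, biholomorphic for $t \neq 0$, such that the Lagrangian subspaces $f(x)$, $x \in X$ general, have no nonzero vector in common.
\end{proposition}

\begin{proof}
Embed $S \subset \PN(W)$ anticanonically, $W = H^0(S,-K_S)^*$, $N = \dim W$. Let $s = (s_1,\dots,s_N)$ be a basis of the free sheaf $\pi_*(-K_{\X/\Delta})$. The $s_i$ remain linearly independent on $X$. They define a meromorphic map $\X \dashrightarrow \PN_{N-1} \times \Delta$ which embeds $X_t$ for $t \neq 0$, and whose image is cut out by forms with coefficients holomorphic in $t$. The condition that a linear isomorphism $W \to \KC^N$ carries $S$ into this image is a system of polynomial equations over $K$. It is solvable for every small $t \neq 0$, hence over a finite extension of $K$. Let $\Psi \in {\rm Hom}(\KC^N,W) \otimes K$ be the inverse of a solution and put $f = [\Psi \circ s]$.

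We are free to replace $\Psi$ by $t^jg\Psi$ with $g \in G(K)$. The determinant is $G$--invariant, so $\Psi$ is semistable. By semistable reduction (\cite{Mu}, Lemma~5.3) we may assume, after a base change, that $\Psi$ is holomorphic at $t = 0$ and that the closure of $G\Psi(0)$ does not contain $0$. The result is stated in \cite{Mu} for formal series; it applies here because $G(K)$ is dense in $G(\KC(\!(t)\!))$.

For general $x \in X$ we now have $f(x) = [\Psi(0)s(x)]$, and these vectors span the image of $\Psi(0)$. Suppose all $f(x)$ contain $v \neq 0$. Choose $v'$ not orthogonal to $v$ and let $\lambda(c) \in G$ act by $c$ on $v$, by $c^{-1}$ on $v'$ and trivially on $\{v,v'\}^{\perp}$. It fixes every Lagrangian subspace containing $v$ and acts on the corresponding line in $W$, the fiber of $K_S = (\det A)^{\otimes r}$, by $c^r$. Then $\lambda(c)\Psi(0) = c^r\Psi(0)$ tends to $0$ with $c$, a contradiction.
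\end{proof}

\subsection{Free curves} \label{free} By semicontinuity $-K_X$ is big. So $X$ is Moishezon, that is, a smooth proper algebraic space (\cite{Ar}). A {\em rational curve} is a non--constant map $\gamma: \PN_1 \to X$. Its {\em type} is the vector $a \in \KZ^m$ given by
\[\gamma^*T_X \simeq \O(a_1) \oplus \cdots \oplus \O(a_m), \qquad a_1 \ge \cdots \ge a_m.\]
We have $a_1 \ge 2$ and $\sum a_i = r \deg \gamma$. The curve is {\em free} if $a_m \ge 0$; it then has positive degree. We call it a {\em standard line} if
\[a = (2,\underbrace{1,\dots,1}_{r-2},0,\dots,0).\]
For $a,b \in \KR^m$ write $b \prec a$ if $b_1 + \cdots + b_i \le a_1 + \cdots + a_i$ for all $i$, with equality for $i = m$. The entries of $b$ need not be ordered.

The following facts rest only on deformation theory and generic smoothness (\cite{Ko}, II.1 and II.3), and do not require $X$ to be projective.
\begin{enumerate}
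\item A small deformation of a curve of type $a$ has type $\prec a$.
\item There is a countable union $\Xi$ of proper subvarieties of $X$ such that every rational curve not contained in $\Xi$ is free. In particular free curves exist, since limits of lines cover $X$.
\item If $\gamma$ is free, then ${\rm Hom}(\PN_1,X)$ is smooth at $\gamma$, and $\gamma$ extends to a holomorphic family $\gamma_t: \PN_1 \to X_t$. A very general deformation of $\gamma$ in $X$ is not contained in $\Xi$ and avoids any given subvariety of codimension two.
\end{enumerate}

\section{Surfaces in the limit}

\subsection{A quadratic form} For $x,y \in \KR^m$ put
\[\deg x = \frac{1}{r}\sum x_i, \qquad \la x,y \ra = \sum x_iy_i - \deg x \deg y, \qquad \|x\|^2 = \la x,x \ra.\]
Since $r^2 > 2m$, we have $\sum x_i^2 \ge 2(\deg x)^2$, and therefore
\begin{equation} \label{pos}
\|x\|^2 \ge \frac{1}{2}\sum x_i^2 \ge (\deg x)^2.
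\end{equation}
So the form is positive definite. Summation by parts shows
\begin{equation} \label{abel}
b \prec a, \quad x_1 \ge \cdots \ge x_m \quad \Longrightarrow \quad \la x,b \ra \le \la x,a \ra,
\end{equation}
with equality if and only if the $i$--th partial sums of $a$ and $b$ agree whenever $x_i > x_{i+1}$. Taking $x = b$ we see that two types $b \prec a$ satisfy $\|b\| < \|a\|$ unless $b = a$.

\begin{lemma} \label{int}
Let $a$ be the type of a free curve of degree one and $J = a_1$. Let $e \in \KZ^m$ with $\deg e \in \KZ$. Then
\[J\|e\|^2 \ge 2\la a,e \ra.\]
For $J \ge 3$ equality implies $\deg e = 0$. For $J = 2$ it implies $e \in \B_0 \cup \B_1$, where
\[\B_0 = \{e \mid \deg e = 0, \; e_i \in \{0,a_i-1\} \mbox{ for all } i\}, \qquad \B_1 = a - \B_0.\]
\end{lemma}

\begin{proof}
Let $x = a/J \in [0,1]^m$, $y = \deg x = 1/J \le \frac{1}{2}$ and $d = \deg e$. Then
\begin{align*}
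\|e\|^2 - 2\la x,e \ra &= \sum e_i(e_i+1-2x_i) - d(r+d-2y) \\
&= \sum (e_i-1)(e_i-2x_i) + (r-d)(d-2y).
\end{align*}
As the $e_i$ are integers, every term of the two sums is non--negative. For $2-r \le d \le 0$ the first line is $\ge 0$ and can vanish only for $d = 0$. For $1 \le d \le r-1$ the second line is $\ge 0$ and can vanish only for $d = 1$, $J = 2$. If $J = 2$, the vanishing of the respective sum says $e \in \B_0$ or $e \in \B_1$. For all other $d$ we have $|d-y| > r-1$, and (\ref{pos}) gives the strict inequality
\[\|e-x\|^2 > (r-1)^2 > \frac{r}{2} \ge \sum x_i \ge \|x\|^2. \qedhere\]
\end{proof}

\subsection{Flags} Let $\Sigma$ be a smooth projective surface and $\varphi: \Sigma \to X$ a holomorphic map. A {\em flag} is a chain of saturated subsheaves
\[0 = T_0 \subset T_1 \subset \cdots \subset T_m = \varphi^*T_X, \qquad {\rm rk}\, T_i = i.\]
Put $M_i = c_1(T_i/T_{i-1})$ and $M = (M_1,\dots,M_m)$. For a divisor $D$ on $\Sigma$, the vector $M.D \in \KZ^m$ has the integer degree $\varphi^*h.D$. Define
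\[M^2 = \sum M_i^2 - (\varphi^*h)^2.\]
If $M \equiv \sum v_\alpha D_\alpha$ with vectors $v_\alpha$ and divisors $D_\alpha$, then $M^2 = \sum \la v_\alpha,v_\beta \ra D_\alpha.D_\beta$.

\begin{proposition} \label{flag}
For every flag the following holds.
\begin{enumerate}
\item $M^2 \ge 0$.
\item If a smooth curve $R \subset \Sigma$ is contracted by $\varphi$, then $M.R \prec 0$. If $R$ is smooth rational and $\varphi|_R$ has type $a$, then $M.R \prec a$.
\item If $M^2 = 0$, then the $T_i$ are subbundles, and $\varphi$ contracts every smooth rational curve $R$ with $M_i.R \le 1$ for all $i$.
\end{enumerate}
\end{proposition}

\begin{proof}
The sheaf $T_i/T_{i-1}$ is a line bundle twisted by the ideal of a finite scheme $Z_i$. By (\ref{chern}),
\[(\varphi^*h)^2 = 2\,{\rm ch}_2(\varphi^*T_X) = \sum M_i^2 - 2\sum {\rm length}(Z_i),\]
which proves (1). The map $\det T_i \to \bigwedge^i\varphi^*T_X$ vanishes in finitely many points only, so it is nonzero on $R$. This gives (2). If $M^2 = 0$, all $Z_i$ are empty. On a curve $R$ as in (3), the bundle $\varphi^*T_X$ is then filtered by line bundles of degree $\le 1$, and the differential $\O(2) \to \varphi^*T_X|_R$ must vanish.
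\end{proof}

Suppose $\Sigma$ is fibered over a curve, with general fiber $F \simeq \PN_1$ of type $a$. On the generic fiber, the graded pieces of the Harder--Narasimhan filtration of $\varphi^*T_X$ have the form $\O(j) \otimes V_j$. Any choice of full flags in the vector spaces $V_j$ gives a flag on $\Sigma$ with $M.F = a$. We call such a flag {\em adapted}.

\section{Rational curves}

A free rational curve in $X$ will be called {\em minimal} if the norm $\|a\|$ of its type is as small as possible among all free curves. Minimal curves exist by (\ref{pos}). They are birational onto their image, and by (\ref{abel}) their small deformations are minimal of the same type. The aim of this section is

\begin{theorem} \label{lines}
Every minimal curve in $X$ is a standard line.
\end{theorem}

\subsection{Descent}

\begin{lemma} \label{descent}
Let $\varphi: \Sigma \to X$ be generically finite with image not contained in $\Xi$. Let $\Gamma \subset \Sigma$ be a smooth rational curve with $\Gamma^2 \ge 2$. Then $\varphi|_\Gamma$ is not a minimal curve.
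\end{lemma}

\begin{proof}
Assume it is minimal, of type $a$. After blowing up points of $\Gamma$ we have $\Gamma^2 = 2$. The surface $\Sigma$ is rational, and $|\Gamma|$ maps it birationally onto a quadric in $\PN_3$. So $\Sigma$ is a blow up of $\PN_1 \times \PN_1$ or of ${\mathbb F}_2$ away from $\Gamma$, and $\Gamma$ is a section of a ruling with general fiber $F$. A very general fiber does not map into $\Xi$. Hence its type $a'$ is that of a free curve, and $\|a'\| \ge \|a\|$.

We choose an adapted flag as follows. The Harder--Narasimhan filtration on the generic fiber induces a filtration of $\varphi^*T_X|_\Gamma$ by subbundles, and the $V_j$ are the stalks of the graded pieces at the generic point of $\Gamma$. Split each graded piece into line bundles of decreasing degree and use the resulting flags in the $V_j$.

Let $E_k$ be the total transforms of the exceptional curves, $e_k = M.E_k$ and $b = M.\Gamma \prec a$. Then
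\[M \equiv a'\Gamma + (b-2a')F - \sum e_kE_k, \qquad M^2 = 2\la a',b \ra - 2\|a'\|^2 - \sum \|e_k\|^2.\]
Proposition~\ref{flag} and (\ref{abel}) give
\[\|a'\|^2 \le \la a',b \ra \le \la a',a \ra \le \|a'\|\,\|a\| \le \|a'\|^2.\]
So equality holds throughout: $a' = a$, $M^2 = 0$ and all $e_k$ vanish. Moreover, whenever $a_i > a_{i+1}$, the subbundle $T_i|_\Gamma$ has degree $a_1 + \cdots + a_i$. The filtration induced on $\Gamma$ is therefore the Harder--Narasimhan filtration of $\varphi^*T_X|_\Gamma$, and by our choice of the flag $b = a$. Thus
\[M \equiv a(\Gamma - F).\]
In the case of $\PN_1 \times \PN_1$, the class $M$ is zero on the second ruling. Its members are contracted by Proposition~\ref{flag}(3), but $\varphi$ is generically finite. In the case of ${\mathbb F}_2$, the strict transform $R$ of the negative section has $M.R = -a$. So $R$ is contracted, although $\varphi^*h.R = -\deg a \neq 0$. Both cases are absurd.
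\end{proof}

\subsection{The degree} We produce surfaces as in Lemma~\ref{descent} by degenerating those of Lemma~\ref{ruled}.

\begin{proposition} \label{degone}
Every minimal curve has degree one.
\end{proposition}

\begin{proof}
Let $\gamma$ be minimal of degree $\ge 2$. We may assume $\gamma(\PN_1) \not\subset \Xi$. Extend it to a family $\gamma_t$. Via $f$ this is a morphism $\PN_1 \to S$ over $K$. It is birational onto its image, for otherwise the cycles $\gamma_{t*}\PN_1$ and their limit $\gamma_*\PN_1$ would be multiple. Take $Y$ and $\Gamma$ from Lemma~\ref{ruled} and put
\[\nu = \dim |\Gamma| = \Gamma^2 + 1 \ge 3.\]
Spreading out and eliminating indeterminacies, we obtain a normal threefold $\Y$, projective over $\Delta$ with generic fiber $Y$, and a holomorphic map $\Phi: \Y \to \X$ over $\Delta$. After base change and normalization the central fiber $\Y_0$ is reduced.

Let $P$ be the closure, in the relative Chow space of $\Y$, of the union of the linear systems $|\Gamma_t|$, $t \neq 0$. It is irreducible of dimension $\nu+1$ and proper over $\Delta$. Direct image of cycles is a holomorphic map $\Phi_*$ from $P$ to the cycle space of $\X$ (\cite{Ba}). It is generically finite, because $\Phi$ is generically finite on $\Y_t$ for $t \neq 0$. So the fiber of $\Phi_*P$ over $t = 0$ has pure dimension $\nu$, and it contains $\gamma_*\PN_1$. Choose an irreducible component $P'$ of the central fiber of $P$ such that $\Phi_*P'$ has dimension $\nu$ and contains $\gamma_*\PN_1$.

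The cycles in $\Phi_*P'$ are limits of rational curves. Since $\gamma_*\PN_1$ is reduced and irreducible, so are the nearby cycles, and their normalizations are small deformations of $\gamma$: a bubble would contribute a further component to the limit cycle. Hence they are minimal curves. A general $D \in P'$ therefore has exactly one component $C$ not contracted by $\Phi$, and $\Phi$ maps $C$ birationally onto a rational curve, which is minimal for $D$ in a non--empty open set. The curves $C$ form a $\nu$--dimensional family on one component $\Sigma$ of $\Y_0$. The map $\Phi|_\Sigma$ is generically finite, and its image contains $\gamma(\PN_1)$, so it is not contained in $\Xi$.

We claim that the curves $C$ form a linear system. Consider $H^0(Y,\O(\Gamma))$ as a space of meromorphic functions on $\Y$. It has a $K$--basis $\sigma_0,\dots,\sigma_\nu$ which is regular at the general point of $\Sigma$ and restricts to linearly independent functions on $\Sigma$. Indeed, $t$ has order one along $\Sigma$; take an orthonormal basis over $\KC(\!(t)\!)$ for the norm defined by this order, and truncate. Every $D \in P'$ is a limit of divisors
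\[\Gamma_t + {\rm div}\Big(\sum c_i(t)\sigma_i\Big),\]
where the $c_i$ are Puiseux series, normalized so that $c(0)$ is finite and nonzero. On a dense open subset of $\Sigma$, independent of $D$, the cycle $D$ is thus the zero divisor of $\sum c_i(0)\sigma_i|_\Sigma$. So the curves $C$ are components of members of a linear system of dimension $\nu$. As they depend on $\nu \ge 2$ parameters, this system is not composed with a pencil, and the general $C$ is the moving part of its general member.

Resolve the singularities of $\Sigma$ and the base points of the system. By Bertini's theorem the general $C$ becomes a smooth rational curve, and $C^2 \ge \nu - 1 \ge 2$. This contradicts Lemma~\ref{descent}.
\end{proof}

\subsection{Bend and break}

\begin{proof}[Proof of Theorem~\ref{lines}]
Let $\gamma$ be minimal of type $a$, with $\gamma(\PN_1) \not\subset \Xi$. It has degree one. Put $J = a_1$ and assume $\gamma$ is not a standard line. Then $J \ge 3$, or $J = a_2 = 2$.

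Choose distinct points $p_1,\dots,p_J \in \PN_1$ with $\gamma(p_1) \notin \Xi$. As the type is constant near $\gamma$, evaluation at these points is a map of constant rank on ${\rm Hom}(\PN_1,X)$ near $\gamma$. Its fibers have dimension $h^0(\gamma^*T_X(-J))$, which by assumption exceeds the dimension of the group of automorphisms of $\PN_1$ fixing the $p_j$. We obtain a smooth projective curve $B$ and a generically finite rational map
\[\PN_1 \times B \dashrightarrow X\]
which contracts each $\{p_j\} \times B$ and has type $a$ on the general fiber $F = \PN_1 \times \{b\}$. Resolve it by blowing up points to get $\varphi: \Sigma \to X$, and take an adapted flag.

Let $D$ be the class of $\{p\} \times B$ and let $E_k$ be the total transforms of the exceptional curves. Write $M \equiv aD + \beta F - \sum e_kE_k$. The strict transform of $\{p_j\} \times B$ is $D_j \equiv D - \sum_{k \in I_j}E_k$, with disjoint index sets $I_j$; let $I$ be their union. Since $D_j$ is contracted, $\la a,M.D_j \ra \le 0$, that is, $\la a,\beta \ra \le \sum_{k \in I_j}\la a,e_k \ra$. Averaging over $j$ yields
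\[0 \le M^2 = 2\la a,\beta \ra - \sum_k \|e_k\|^2 \le \sum_{k \in I}\Big(\frac{2}{J}\la a,e_k \ra - \|e_k\|^2\Big) - \sum_{k \notin I}\|e_k\|^2.\]
By Lemma~\ref{int} no term on the right is positive. Hence $M^2 = 0$, $e_k = 0$ for $k \notin I$, and equality holds in Lemma~\ref{int} for every $e_k$.

{\em Case $J \ge 3$.} All $e_k$ have degree zero, so all exceptional curves have degree zero. By the rigidity lemma, $\varphi$ does not contract all exceptional curves over $\{p_1\} \times B$. One of them therefore gives a rational curve through $\gamma(p_1)$. It is free, hence of positive degree, a contradiction.

{\em Case $J = 2$.} Let $\B = \B_0 \cup \B_1$. This set contains $0$ and all $e_k$, and it is stable under $e \mapsto a-e$. The only blow ups with $e_k \neq 0$ are the successive ones along the two disjoint sections. So for a component $R$ of a fiber of $\Sigma \to B$, the vector $M.R$ is of the form $(a-e)-e'$ if $R$ is the strict transform of the original fiber, and of the form $e-e'$ otherwise, where $e$ and $e'$ are among the $e_k$ or zero. In either case
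\[M.R = u - u', \qquad u,u' \in \B.\]
If $R$ is not contracted, some entry of $u-u'$ is $\ge 2$ by Proposition~\ref{flag}(3). Two elements of $\B_0$, or two of $\B_1$, differ by at most one in each entry, and an element of $\B_0$ is entrywise at most any element of $\B_1$. So $u \in \B_1$, $u' \in \B_0$, and $R$ has degree one.

As a fiber has total degree one, it has exactly one component that is not contracted. The remaining fiber components together with $D_1$ and $D_2$ are $\rho(\Sigma)$ curves, where $\rho(\Sigma)$ is the Picard number. They are contracted by a generically finite map, so their intersection matrix is negative definite. This is impossible on a projective surface.
\end{proof}

\section{Planes}

A {\em plane} in $X$ is a generically finite rational map $\PN_2 \dashrightarrow X$ which is holomorphic along some line and restricts on it to a standard line.

\begin{proposition} \label{noplane}
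There is no plane in $X$.
\end{proposition}

\begin{proof}
Suppose there is one. Then the general line of $\PN_2$ is standard, by \ref{free}(1); let $a$ be its type. Blow up a general point $z \in \PN_2$, with exceptional curve $D$, and resolve the indeterminacies, with total transforms $E_k$. We get $\varphi: \Sigma \to X$, and $\Sigma$ is fibered by the lines through $z$. Take an adapted flag. With $H$ the class of a line, $b = M.D$ and $e_k = M.E_k$,
\[M \equiv (a+b)H - bD - \sum e_kE_k, \qquad M^2 = \|a\|^2 + 2\la a,b \ra - \sum \|e_k\|^2.\]
Here $\|a\|^2 = r+1$, and $b \prec 0$ since $D$ is contracted. On the general fiber $T_1$ is the tangent bundle of the fiber. As the plane is immersive at $z$, the bundle $T_1|_D$ is the tautological one, so $b_1 = -1$. Hence $\la a,b \ra = b_1 + (b_1 + \cdots + b_{r-1}) \le -1$ and
\begin{equation} \label{budget}
M^2 + \sum \|e_k\|^2 \le r-1.
\end{equation}

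Assume some $e = e_k$ has degree $d \neq 0$. By (\ref{pos}) and (\ref{budget}) we have $|d| \le r-1$, and so
\[\|e\|^2 \ge \sum |e_i| - d^2 \ge |d|(r-|d|) \ge r-1.\]
Then equality holds here and in (\ref{budget}): $M^2 = 0$, the entries of $e$ are $0$ or $\pm 1$, and the other $e_k$ vanish. For every irreducible exceptional curve $R \neq D$ the vector $M.R$ is now $0$ or $\pm e$. By Proposition~\ref{flag}(3) all these curves are contracted, contradicting $d \neq 0$.

So $\varphi^*h$ has degree zero on $D$ and on all $E_k$, which means $\varphi^*h = H$. But $H^2 = 1$, whereas $(\varphi^*h)^2$ is even by (\ref{chern}).
\end{proof}

\section{Vector fields}

In view of Proposition~\ref{noplane}, Theorem~\ref{main} is a consequence of

\begin{proposition} \label{plane}
If $X \not\simeq S$, then there is a plane in $X$.
\end{proposition}

We need two lemmas. Fix $f$ as in Proposition~\ref{triv}. It turns each $\xi \in \g$ into a meromorphic vector field on $\X$, tangent to the fibers and holomorphic outside $X$. Let $k \ge 0$ be the least integer such that $t^k\xi$ is holomorphic for all $\xi$, and let $U$ be the image of the linear map
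\[\theta: \g \lra H^0(X,T_X), \qquad \theta(\xi) = (t^k\xi)|_X.\]

\begin{lemma} \label{action}
If $X \not\simeq S$, then $U$ is a nonzero abelian Lie algebra, and it integrates to an algebraic action of the vector group $U$ on $X$.
\end{lemma}

\begin{proof}
If $k = 0$, then $G$ acts on $\X$, preserving the fibers. An Ehresmann connection invariant under the compact group $Sp(n)$ identifies $X$ equivariantly with $Sp(n)/U(n)$. This space has just two invariant complex structures, conjugate to each other and both isomorphic to $S$.

So $k > 0$. Then $U \neq 0$ by the choice of $k$, and $[t^k\xi,t^k\eta] = t^k \cdot t^k[\xi,\eta]$ vanishes on $X$. For nilpotent $\xi$ the flow $\exp(ct^k\xi)$ on $S \times \Delta$ is polynomial in $c$. The flow on $\X$ thus extends to a meromorphic map $\PN_1 \times \X \dashrightarrow \X$, and the flow of $\theta(\xi)$ on $X$ is algebraic. It remains to note that nilpotent elements span $\g$.
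\end{proof}

For $x \in X$ let $U_x \subset U$ be the space of fields vanishing at $x$. As $U$ is abelian, $U_x$ is constant along each orbit.

\begin{lemma} \label{stab}
If $X \not\simeq S$, then $U_x \neq 0$ for general $x \in X$.
\end{lemma}

\begin{proof}
Denote by $\p_z \subset \g$ the isotropy algebra of $z \in S$. Let $x \in X$ be a point where $f$ is holomorphic and let $x(t)$ be a local section of $\pi$ through $x$. Any $\xi \in \p_{f(x)}$ extends to a holomorphic family $\xi(t) \in \p_{f(x(t))}$. The field $t^k\xi(t)$ is holomorphic on $\X$, vanishes along the section and restricts to $\theta(\xi)$ on $X$. Hence
\[\theta(\p_{f(x)}) \subset U_x.\]
Suppose $U_x = 0$ for general $x$. Since $\theta \neq 0$, there is $\eta \neq 0$ in $\g$ orthogonal to $\ker\theta$ for the Killing form. It lies in $\p_{f(x)}^{\perp}$, the nilradical of $\p_{f(x)}$, and so it maps $\KC^{2n}$ into the Lagrangian subspace $f(x)$. All these subspaces then contain the image of $\eta$, contrary to Proposition~\ref{triv}.
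\end{proof}

\begin{proof}[Proof of Proposition~\ref{plane}]
Consider the rational map $\tau: x \mapsto U_x$ from $X$ to a Grassmannian of subspaces of $U$. A nonzero vector field does not vanish at the general point, so $\tau$ is non--constant by Lemma~\ref{stab}. The pullback of a general hyperplane section is a nonzero effective divisor. As $X$ is Moishezon, its class is $\delta h$ with $\delta \neq 0$.

By Theorem~\ref{lines} there is a standard line $\gamma$. We choose it general, so that it avoids the indeterminacy locus of $\tau$ and $\tau(x) = U_x$ holds at its general point. Then $\tau \circ \gamma$ has degree $\delta$ and is non--constant. Let
\[0 \lra U' \lra U \otimes \O_{\PN_1} \lra Q \lra 0\]
be the pullback of the tautological sequence. The bundle $Q$ has positive degree, so there is a nonzero map $\O(1) \to Q$. By continuity $U'_p \subset U_{\gamma(p)}$ for every $p \in \PN_1$. Therefore
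\[(p,u) \longmapsto \exp(u)\gamma(p)\]
is a well defined morphism from the total space of $Q$ to $X$. The total space of $\O(1)$ is the complement of a point in $\PN_2$, with the zero section as a line. We obtain a rational map $\PN_2 \dashrightarrow X$, holomorphic along this line and equal to $\gamma$ on it.

The general fiber of $\O(1)$ is mapped onto a one--dimensional orbit of a subgroup of $U$. If the image of $\PN_2$ were a curve, $\gamma(\PN_1)$ would be the closure of such an orbit and $\tau \circ \gamma$ would be constant. So the map is generically finite, and it is a plane.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{global}]
Any two points of the base are joined by a chain of discs, so we may assume the base is a disc. Since $H^1(S,T_S) = 0$ (\cite{Bott}), the points $t$ with $H^1(X_t,T_{X_t}) \neq 0$ form a discrete set. Over its connected complement the family is locally trivial, with fiber $S$. The remaining fibers are smooth limits of $S$, and Theorem~\ref{main} applies.
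\end{proof}

\end{document}
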